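\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,times}

\title[Blowup from Gevrey data]{Finite time blowup from Gevrey data for the Euler and the unforced hypodissipative Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\LL{{\mathcal L}}
\def\DD{{\mathcal D}}
\def\MM{{\mathcal M}}
\def\NN{{\mathcal N}}
\def\eps{\varepsilon}

\begin{document}

\begin{abstract}
For incompressible flows in $\RR^3$, with no boundary and no external force, we show the following.\\
(a) There is a finite energy datum of {\em Gevrey class} whose Euler solution blows up in finite time.\\
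(b) The same holds for the Navier--Stokes equations with {\em dissipation} $\nu(-\Delta)^\alpha$, for every $\nu>0$ and every sufficiently small $\alpha>0$.\\
(c) In both cases the velocity stays bounded, and its gradient is at most a negative power of the time remaining to blowup.
\end{abstract}

\maketitle

\section{Introduction}

A solution of the Euler equations which starts in an analytic or Gevrey class stays in that class for as long as it is smooth~\cite{BB,KV}. Constantin, Kukavica, and Vicol~\cite{CKV} showed that, in Lagrangian variables and for a short time, even the Gevrey radius is preserved. Behind these results is the question whether such a solution can cease to exist.

For less regular data the answer is known. Elgindi~\cite{E} obtained blowup from $C^{1,\gamma}$ velocities, and Chen and Hou~\cite{CH} from smooth velocities in the presence of a wall. C\'ordoba and Mart\'inez-Zoroa~\cite{CMZ} introduced a cascade of layers, each amplified by the preceding ones, which gives blowup with a force; Alp\"oge and Buckmaster~\cite{AB} made the force smooth. Blowup from $C^\infty$ data with neither force nor boundary was proved in 2026 by OpenAI~\cite{O} and by Alp\"oge, Buckmaster, and Coiculescu~\cite{ABC}; see also Zheng~\cite{Z}. For the Navier--Stokes equations with a small power of the Laplacian, C\'ordoba, Mart\'inez-Zoroa, and Zheng~\cite{CMZZ} proved blowup with a force.

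Here we obtain blowup for the Euler equations from Gevrey data (Theorem~\ref{thm:euler}), and for the hypodissipative equations without a force (Theorem~\ref{thm:ns}). To our knowledge both statements are new. They have a common difficulty. For a $C^\infty$ datum, the seed of a layer of frequency $\mu$ only has to be smaller than all powers of $1/\mu$. In a Gevrey class it has to be as small as $\exp(-\mu^c)$, and fractional dissipation imposes the same smallness after any positive time. The flow must therefore amplify frequency $\mu$ by $\exp(\mu^c)$, and must not amplify the errors as well.

\subsection{Perturbations in Lagrangian coordinates}
We treat both problems at once by writing
\begin{equation}\label{eq:NS}
u_t+u\cdot\nabla u+\nabla p+\nu(-\Delta)^\alpha u=0,\qquad \nabla\cdot u=0,\qquad u(0)=u_0
\end{equation}
on $\RR^3$, with $\nu\ge0$ and $0<\alpha\le 1/20$. A solution is called {\em smooth} if it is continuous in time with values in every $H^m$. Let $X(a,t)$ be its flow map, and set
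\[
F=\nabla X,\qquad A=F_tF^{-1}=(\nabla u)\circ X .
\]
The field $u+\tilde u$ is another solution exactly when $b=\tilde u\circ X$ satisfies
\begin{equation}\label{eq:pert}
b_t+Ab+(F^{-1}b\cdot\nabla)b+\LL b+F^{-T}\nabla\pi=0,\qquad \nabla\cdot(F^{-1}b)=0,
\end{equation}
where, with a constant $0<c_\alpha\le C\alpha$,
\begin{equation}\label{eq:L}
\LL b(a)=\nu c_\alpha\int_{\RR^3}\frac{b(a)-b(a+\ell)}{|X(a+\ell)-X(a)|^{3+2\alpha}}\,d\ell .
\end{equation}

\subsection{Short waves in Lagrangian coordinates}
Let $\xi$ be a unit vector and $\zeta=F^{-T}\xi$. To leading order, the amplitude $b\perp\zeta$ of a wave with phase $\lambda\xi\cdot a$ solves the equation of~\cite{CC,FV,LH},
\begin{equation}\label{eq:amp}
b'=\bigl(B[F,\xi]-d\bigr)b,\qquad B[F,\xi]b=-Ab+2\zeta\,\frac{\zeta\cdot Ab}{\zeta\cdot\zeta},
\end{equation}
with damping $d=\nu|\lambda\zeta|^{2\alpha}$. When $d=0$ this equation conserves $\zeta\cdot b$. At the label $a=0$ write $b=Fy'$ with $y(0)=0$, so that $y$ is a curve in the plane $\xi^\perp$. Adding the velocity $H\lambda^{-1}b\sin(\lambda\xi\cdot a)$ changes $F$ at this label to approximately $F(I+Hy\otimes\xi)$. The construction rests on the geometry of the plane curve $y$.

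\subsection{Gevrey and analytic norms}
As in~\cite{CKV}, the space $G_{s,\delta}$ is defined by the norm
\[
\|f\|_{G_{s,\delta}}=\sum_{\beta}\frac{\delta^{|\beta|}}{|\beta|!^s}\|\partial^\beta f\|_{H^2}.
\]
We also use functions on $\RR^3\times\TT^n$, $n\le2$, which are holomorphic in the strip where all imaginary parts are at most $r$. Their supremum on this strip is denoted by $|f|_r$. We let $\|f\|_r^2$ be the average of $\|f(\cdot+ie)\|_{L^2}^2$ over the slices $e\in\{\pm r\}^{3+n}$. Thus
\begin{equation}\label{eq:norm}
\|f\|_r^2=\int\prod_i\cosh(2rk_i)\,|\hat f(k)|^2\,dk ,\qquad\text{and we set}\quad \|f\|_{r,\gamma}=\|\langle\partial\rangle^\gamma f\|_r .
\end{equation}
Dot products are extended to complex vectors bilinearly.

\subsection{Main results}

\begin{theorem}[\bf Blowup for the Euler equations from Gevrey data]\label{thm:euler}
Let $\nu=0$. There exist $s_0<\infty$ and a divergence-free $u_0$, belonging to $G_{s,\delta}$ for all $s\ge s_0$ and all $\delta>0$, whose smooth solution has a finite maximal time of existence $T_*$. Moreover, for some $C>0$ and all $t<T_*$,
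\begin{equation}\label{eq:main}
\|u(t)\|_{L^\infty}\le C,\qquad \|\nabla u(t)\|_{L^\infty}\le \frac{C}{(T_*-t)^{C}},\qquad \int_0^{T_*}\|\nabla u\|_{L^\infty}\,dt=\infty .
\end{equation}
\end{theorem}

In particular, the local Lagrangian Gevrey solutions of~\cite[Theorem 1.1]{CKV} need not be global in three dimensions.

\begin{theorem}[\bf Blowup with dissipation and without force]\label{thm:ns}
There exists $\alpha_0>0$ such that, for every $\alpha\in(0,\alpha_0]$ and every $\nu>0$, the conclusions of Theorem~\ref{thm:euler} hold for \eqref{eq:NS}, with the same $s_0$.
\end{theorem}

\begin{remark}[\bf Range of the exponents]
The proof gives a very large $s_0$ and a very small $\alpha_0$, which we have not computed. It does not reach real-analytic data, nor the classical case $\alpha=1$.
\end{remark}

\begin{remark}[\bf Relation to earlier constructions]
The cascade of layers is the idea of~\cite{CMZ}. From~\cite{O} we take the use of a sequence of exact solutions, each obtained by adding one localized wave, and the mechanism in which this wave grows while the shear of the previous wave tilts it at a quadratic rate. Treating phases as independent variables is standard in geometric optics~\cite{JMR}. No result of these papers is used below.

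Two further ingredients give the amplification $\exp(\mu^c)$. First, each wave is started just before an {\em inflection point} of the previous curve $y$, and we show that its own curve then has an inflection point as well (Section~\ref{sec:ode}). The number of $e$-foldings can then be a large power of the size of all older layers, while the deformation stays polynomial. Second, a thin layer amplifies perturbations only at a rate proportional to their {\em tangential} frequency (Section~\ref{sec:long}). As for the hydrostatic equations~\cite{KTVZ}, this costs a small part of the radius of analyticity and nothing more. It keeps the mean flow generated by the new wave under control.
\end{remark}

\section{Reduction to a single step of the cascade}\label{sec:red}

This section derives both theorems from two propositions. The change $u\mapsto\Lambda u(x,\Lambda t)$ multiplies $\nu$ by $\Lambda$, so we may assume that $\nu$ is less than a small absolute constant.

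We use absolute constants $\eps,K,K_1,K_2,K_3,\alpha_0$, chosen in this order, and a parameter $M$ which is large in terms of all of them. Put
\[
\tau=M^{-2K},\qquad \rho_0=M^{-K_1},\qquad \lambda=M^{K_2},\qquad M^+=M^{K_3},\qquad \mu=(M^+)^{K_2}.
\]
We take $\alpha\le\alpha_0$ so small that $\mu^{10\alpha}\le M$. The letter $C$ denotes constants which may depend on $\eps,K,K_1$, but not on $K_2,K_3,\alpha,\nu,M$.

\begin{definition}\label{def}
A {\em stage of size $M$} on $[0,T]$, where $M^{-5}\le T\le1$, consists of the following.

(i) The flow map $X^-$ of a smooth solution, such that $F^-=\nabla X^-$ obeys $|\partial_t^jF^-|_{1/M}\le M$ for $j\le4$. We write $F_0(t)=F^-(0,t)$.

(ii) A unit vector $\xi$, a function $d(t)$ with $\|d\|_{C^1}\le M$, and a curve $y\colon[0,T]\to\xi^\perp$ with $y(0)=0$ and $\|y\|_{C^4}\le M$. The vector $b=F_0y'$ solves $b'=(B[F_0,\xi]-d)b$, and for $t\in[0,T]$
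\begin{equation}\label{eq:infl}
y'(T)\times y''(T)=0,\quad |y'(T)\times(y(t)-y(T))|\ge\frac{(T-t)^3}{M},\quad |\xi\cdot(F_0^{-1}F_0'y')(T)|\ge\frac1M .
\end{equation}
These data determine a number $H$ by \eqref{eq:H} below, and $M^{7K}\le|H|\le M^{9K}$.

(iii) Vector fields $Z(a,\theta,t)$ and $Y(a,t)\perp\xi$, where $\theta\in\TT$, such that $Y(0,t)=Hy(t)$ and
\begin{equation}\label{eq:Z}
|\partial_t^j(Z,Y)|_{\rho_0}\le\rho_0^{-1}\quad(j\le4),\qquad |\partial_t^j(Z-F^-Y\sin\theta)|_{\rho_0}\le\lambda^{-1/10}\quad(j\le2).
\end{equation}
With $X=X^-+Z/\lambda$, the map $a\mapsto X(a,\theta_0+\lambda\xi\cdot a,t)$ is a volume preserving diffeomorphism for every $\theta_0$. For $\theta_0=0$ it is the flow map $X^\sharp$ of a smooth solution $u$, called the solution of the stage.
\end{definition}

From now on $D=\nabla_a+\lambda\xi\partial_\theta$, $F=DX$, and $A=F_tF^{-1}$. By \eqref{eq:Z},
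\begin{equation}\label{eq:F}
F=F^-(I+\cos\theta\,Y\otimes\xi)+O(M^C\lambda^{-1/10})
\end{equation}
on the strip of width $\rho_0/2$, together with two time derivatives.

\begin{proposition}[\bf Amplification]\label{prop:A}
The solution of a stage of size $M$ satisfies $\|\nabla u(T)\|_{L^\infty}\ge M$. Moreover, there exist a unit vector $\eta$, times $T-2\tau\le t_0<T^+\le T$, a continuous weight $w\colon[0,T^+]\to(0,1]$, and a curve $y^+$ with the following properties.

{\rm(a)} $w\le e^{-2M}$ on $[0,t_0]$.

{\rm(b)} The $3\times3$ propagator $U$ of $b'=B[F(0,0,\cdot),\eta]\,b$ obeys
\begin{equation}\label{eq:U}
e^{M^4|t-t'|}\bigl(1+|U(t,t')|\bigr)\le M^C\frac{w(t)}{w(t')}\qquad\text{for $t'$ between $t_0$ and $t$}.
\end{equation}

{\rm(c)} The data $X^\sharp$, $\eta$, $d^+=\nu|\mu F(0,0,t)^{-T}\eta|^{2\alpha}$, and $y^+$ satisfy {\rm(i)} and {\rm(ii)} with size $M^+$ on $[0,T^+]$. Also $|(y^+)'(t_0)|\le M^Cw(t_0)$.
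\end{proposition}

\begin{proposition}[\bf Insertion of a wave]\label{prop:B}
Assume {\rm(i)} and {\rm(iii)}, without the condition on $Y(0,t)$. Assume that {\rm(b)} and {\rm(c)} hold for some $0\le t_0<T^+\le T$ and $0<w\le1$. Then the data in {\rm(c)} extend to a stage of size $M^+$, whose solution $u^+$ satisfies
\begin{equation}\label{eq:incr}
\|(u^+-u)(t)\|_{L^\infty}\le\mu^{-1/2},\qquad \bigl\|e^{|\nabla|/\mu^2}\bigl((u^+-u)\circ X^\sharp\bigr)(t)\bigr\|_{L^2}\le w(t)+e^{-M^+} .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:euler} and~\ref{thm:ns}]
We begin by producing one stage. The steady Euler flow $(\sin x_2,\sin x_1,0)$ fixes the origin, where its gradient $A$ is symmetric with eigenvalues $0,\pm1$. Choose an orthonormal basis with $\sqrt2Ae_1=e_2$ and $\sqrt2Ae_2=e_1+e_3$. Along an undamped solution of \eqref{eq:amp}, the vector $y'\times y''$ is a fixed multiple of $\det(\zeta,b,Ab)\,\xi$. Since $\operatorname{tr}A=0$,
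\[
\frac d{dt}\det(\zeta,b,Ab)=2\frac{\zeta\cdot Ab}{|\zeta|^2}\det(\zeta,b,A\zeta)+\det(\zeta,b,A'b),
\]
and here $A'=0$. So at a time when $b=e_1$ and $\zeta\parallel e_2$, the function $y'\times y''$ has a simple zero, and $\zeta\cdot Ab\ne0$.

Now consider the odd field $\operatorname{curl}\bigl(0,0,e^{-|x|^2/R^2}(\cos x_1-\cos x_2)\bigr)$, which has the same gradient at the origin. As $R\to\infty$, its Fourier transform converges weakly to that of the steady flow, with bounded moments. Hence the pressure Hessian at the origin converges. Fixing $R$ large and taking $\nu$ small, we find that $A'$ is small at the origin, so the zero above is still simple.

The dissipation has order less than one. By the Cauchy--Kovalevskaya theorem, this field is therefore the value at time $T=M^{-4}$ of an analytic solution on $[0,T]$, with bounds independent of $M,\nu,\alpha$. Conditions (i) and (iii) hold with $Z=Y=0$. Conditions (b) and (c) hold with $t_0=0$, $T^+=T$, $w=1$, and the wave just described, multiplied by $\exp(-\int d^+)$. This factor does not affect the simple zero, and \eqref{eq:infl} follows from Taylor's formula. Proposition~\ref{prop:B} gives a first stage.

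The two propositions now yield stages of sizes $M_{j+1}=M_j^{K_3}$, with solutions $u_j$ on $[0,T_j]$. We have $T_j-2M_j^{-2K}\le T_{j+1}\le T_j$, so $T_j$ decreases to some $T_*>0$. Let $s_0=1+4K_2K_3$ and $\mu_j=M_j^{K_2K_3}$. By \eqref{eq:incr} and (a), for $s\ge s_0$,
\[
\|(u_{j+1}-u_j)(0)\|_{G_{s,\delta}}\le C\mu_j^4e^{-2M_j}\sum_{m\ge0}\frac{(C\delta\mu_j^2)^m}{m!^{s_0-1}}\le C\mu_j^4\exp\bigl(-2M_j+C_\delta M_j^{1/2}\bigr).
\]
Since $u_1(0)$ is analytic, $u_j(0)$ converges in all these spaces to a datum $u_0$.

Given $t<T_*$, let $j$ be the first index with $t\le T_*-2M_j^{-2K}$. For $i\ge j$, \eqref{eq:incr} and (a) bound each Sobolev norm of $u_{i+1}-u_i$ on $[0,t]$ by a power of $M_i$ times $e^{-2M_i}$. Thus $u=\lim u_i$ is a smooth solution on $[0,T_*)$, and $\|\nabla u(t)\|_{L^\infty}\le M_j^C$. If $j>1$ then $T_*-t<2M_j^{-2K/K_3}$, which gives the second bound in \eqref{eq:main}. The first follows from \eqref{eq:incr}.

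If $u$ extended smoothly beyond $T_*$, continuous dependence on the data would bound $\|\nabla u_j(T_j)\|_{L^\infty}$ uniformly in $j$. But this norm is at least $M_j$. So $T_*$ is maximal, and the usual continuation criterion gives the last assertion of \eqref{eq:main}.
\end{proof}

\section{Amplification near an inflection point}\label{sec:ode}

The purpose of this section is to establish Proposition~\ref{prop:A}. The idea is to take $\eta$ orthogonal to $y'$ shortly before the inflection point. The shear of the current layer then tilts the new wave very slowly, which leaves it a long time to grow.

\subsection{The limit equation}
Let $\Phi(\sigma)=\sigma^2-\sigma^3/3$.

\begin{lemma}\label{lem:lim}
There is $\eps\in(0,1/10)$ such that the solutions of
\begin{equation}\label{eq:lim}
(\Phi^2h')'=(\eps^2-\Phi\Phi'')h,\qquad 0<\sigma\le1,
\end{equation}
which are bounded near $0$ are the multiples of one positive solution $h_*$, and $h_*(0+)=0$. Moreover, for some $\sigma_*\in(\eps,1)$, the function $(1/h_*)''$ is positive on $(0,\sigma_*)$ and has a simple zero at $\sigma_*$.
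\end{lemma}

\begin{proof}
In this proof $C$ is independent of $\eps$. In the variable $x=\sigma/\eps$, the function $v=\Phi h$ solves
\[
v''=(x^{-4}+S)v,\qquad S=x^{-4}\bigl((1-\eps x/3)^{-2}-1\bigr)\in[0,C\eps x^{-3}].
\]
For $S=0$ a solution is $v_0=xe^{-1/x}$. We look for $v=v_0\exp\int_1^xe$, so that $e'+2(v_0'/v_0)e+e^2=S$. Solving with $e(x_0)=0$ and letting $x_0\to0$, we obtain a solution with
\[
0\le e\le v_0^{-2}\int_0^xv_0^2S\le C\eps x^{-1}(1+x)^{-1/2}.
\]
The corresponding $h_*$ tends to zero at $0$. The second solution $h_*\int_x^1v^{-2}$ is unbounded there.

With $\beta=\eps/(3-\eps x)$ we have $h_*'/h_*=x^{-2}-x^{-1}+e+\beta$, and hence
\[
x^4h_*\,(1/h_*)''=1-2\beta x^3+2\beta x^2+4x^2e+2x^4e(e+\beta)-x^4S .
\]
For $x\le2\eps^{-1/3}$ the right side is $1-\frac23\eps x^3+O(\eps^{1/3})$. For $1\le x\le 2\eps^{-1/3}$, the equation for $e$ shows that $x\partial_x$ of the error is also $O(\eps^{1/3})$. The lemma follows for small $\eps$.
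\end{proof}

\subsection{Reduction to a planar system}
Until the end of the proof of \eqref{eq:small}, constants $C$ are independent of $K$ and $K_1$. We write $o(1)$ for quantities bounded by $\tau M^C$, and take $K$ large. Put $t_1=T-\tau$ and $t=t_1+\tau\sigma$.

Choose $p_1,p_2\in\xi^\perp$ and $p_3$ so that the vectors $F_0(t_1)p_i$ are orthonormal, $p_1$ is a positive multiple of $y'(t_1)$, and $\xi\cdot p_3>0$. Define $y_1,y_2$ by
\[
(\xi\cdot p_3)\bigl(y(t)-y(t_1)\bigr)=y_1(t)p_1+y_2(t)p_2 ,
\]
and let
\[
\kappa_1=y_1'(t_1),\qquad \kappa_2=-\tfrac12y_2'''(t_1),\qquad \kappa_3=(F_0p_3\cdot F_0'p_1)(t_1).
\]
By \eqref{eq:infl}, $M^{-C}\le|\kappa_i|\le M^C$. The amplitude of the stage is defined as
\begin{equation}\label{eq:H}
H=\frac{2\kappa_1\kappa_3}{\eps^2\kappa_2^2\tau^4}.
\end{equation}
The number $N=H\kappa_2\tau^3$ then satisfies $2\tau^2H\kappa_1\kappa_3=\eps^2N^2$ and $|N|\ge M^{2K-C}$.

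We have $y_2(t_1)=y_2'(t_1)=0$, and $y_2''y_1'=y_2'y_1''$ at $T$. Using the last identity twice gives $y_2''(T)=O(\tau^2M^C)$. Therefore
\begin{equation}\label{eq:taylor}
y_1=\kappa_1\tau(\sigma+o(1)),\qquad Hy_2=N(\Phi(\sigma)+o(1))\qquad\text{in }C^3([-1,1]).
\end{equation}
Set $t_0=t_1-\eps\tau/2$ and $t_2=t_1+\eps\tau/2$. Then
\begin{equation}\label{eq:past}
M^{-C}(t_1-t)^3\le|y_2(t)|\le M^C(t_1-t)^3\qquad\text{for }t\le t_0 .
\end{equation}
This follows from Taylor's formula when $t_1-t$ is below a fixed negative power of $M$, and from the second condition in \eqref{eq:infl} otherwise.

We first replace $F(0,0,t)$ by the model $F_*=F_0(I+Hy\otimes\xi)$, for which
\[
A_*=F_*'F_*^{-1}=F_0'F_0^{-1}+HF_0y'\otimes F_0^{-T}\xi .
\]
Together with \eqref{eq:F}, this already shows that $\|\nabla u(T)\|_{L^\infty}\ge M$.

Let $q=p_3-H(\xi\cdot p_3)y(t_1)$, and let $\eta$ be a unit vector orthogonal to $p_1$ and $q$. The plane orthogonal to $F_*^{-T}\eta$ is spanned by $P=F_*p_1=F_0p_1$ and $F_*q=F_0(p_3+Hy_1p_1+Hy_2p_2)$. Let $E=F_*q-\gamma P$ be orthogonal to $P$. Then $E=E_3+Hy_2E_2$, where $E_i$ is the part of $F_0p_i$ orthogonal to $P$.

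For a solution of $b'=B[F_*,\eta]b$ in this plane, put $m_1=b\cdot P$ and $m_2=b\cdot E$. From $P'=A_*P$, $E'=A_*E-\gamma'P$, and $(P\cdot E)'=0$ we obtain the exact system
\begin{equation}\label{eq:sys}
m_1'=-\frac{\varpi}{|E|^2}m_2,\qquad m_2'=-\frac{2E\cdot P'}{|P|^2}m_1,\qquad \varpi=\gamma'|P|^2-2E\cdot P' .
\end{equation}

For $|\sigma|\le1$, \eqref{eq:taylor} gives
\begin{equation}\label{eq:coef}
\begin{gathered}
|P|^2=1+o(1),\qquad \gamma=H\kappa_1\tau(\sigma+o(1)),\qquad \varpi=H\kappa_1(1+o(1)),\\
|E|^2=(1+N^2\Phi^2)(1+o(1)).
\end{gathered}
\end{equation}
These relations may be differentiated twice in $\sigma$, the last one away from $\sigma=0$. To compute $E\cdot P'$ we use the equation in (ii). It says that $F_0y''+2F_0'y'+dF_0y'$ is parallel to $F_0^{-T}\xi$. Its product with $E_2$ is
\[
y_2''|E_2|^2+2y_1'\,E_2\cdot P'+y_2'\bigl(2F_0'p_2\cdot E_2+d|E_2|^2\bigr)=0 .
\]
Hence $2\kappa_1E_2\cdot P'=-\kappa_2\tau(\Phi''+o(1))$, while $E_3\cdot P'=\kappa_3(1+o(1))$, both in $C^1([-1,1])$. In the unknowns $h=m_1$ and $g=-\tau H\kappa_1N^{-2}m_2$, the system becomes
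\begin{equation}\label{eq:hg}
h_\sigma=\frac{1+o(1)}{\Phi^2+N^{-2}}\,g,\qquad g_\sigma=\bigl(\eps^2-\Phi\Phi''+o(1)\bigr)h .
\end{equation}

\subsection{The weight}
Take the solution with $h=g$ at $t_0$ and $h=1$ at $t_2$. On $[t_0,t_2]$ the first coefficient in \eqref{eq:hg} lies in $[1,2N^2]$ and the second in $[\eps^2/4,2\eps^2]$. So $h$ and $g$ are positive and increasing there, and the Riccati equation for $g/h$ gives $\eps/(3|N|)\le g/h\le1$. For $|\sigma|\le|N|^{-1/2}$ the first coefficient is at least $N^2/4$, so that $(hg)_\sigma\ge\frac12\eps|N|hg$. Consequently
\[
h(t_0)\le\exp\bigl(-\tfrac12\eps|N|^{1/2}\bigr).
\]
Define $w=h$ on $[t_0,t_2]$ and $w=1$ on $[t_2,T]$. On the first interval the forward propagator of \eqref{eq:hg} has nonnegative entries and carries $(h,g)(t')$ to $(h,g)(t)$. It is thus bounded by $C|N|w(t)/w(t')$. On the second interval the coefficients of \eqref{eq:hg} are bounded.

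For $t\le t_0$ put $\delta=t_1-t$. We have $|E_2\cdot P'|\le M^C\delta$ and $|H|\delta^4\ge M^{-C}$. So \eqref{eq:past} gives
\[
|\varpi|\le M^C|H|,\qquad |E|^2\ge M^{-C}H^2\delta^6,\qquad |E\cdot P'|\le M^C|H|\delta^4 .
\]
By \eqref{eq:sys}, the logarithmic derivative of $|m_1|+|m_2|/(|H|\delta^5)$ is then at most $M^C/\delta$ in absolute value. With this $C$ we define
\[
w(t)=h(t_0)\exp\int_t^{t_0}\Bigl(M^4+\frac{M^C}{t_1-t'}\Bigr)dt',\qquad t\le t_0 .
\]
Since $C$ is independent of $K$, we can fix $K$ so that for large $M$
\begin{equation}\label{eq:small}
w(t)\le\exp\bigl(-M^{K-C}+CKM^C\log M\bigr)\le e^{-2M},\qquad t\le t_0 .
\end{equation}
This is (a). From here on $C$ may again depend on $K$ and $K_1$.

All the changes of unknowns above have norms and inverses bounded by $M^C$, and $M^4\tau\le1$. So \eqref{eq:U} holds for the model on the plane spanned by $P$ and $E$. For a general vector, $b\cdot F_*^{-T}\eta$ is conserved and acts on the planar part as a force of size $M^C$. Duhamel's formula gives \eqref{eq:U} for the full model propagator. By \eqref{eq:F}, the true matrix $B$ differs from the model one by $O(M^C\lambda^{-1/10})$ in $C^1$. For large $K_2$, Gr\"onwall's inequality proves (b).

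\subsection{The new inflection point}
Let $b_*$ be the model solution corresponding to $(h,g)$. Let $b$ solve the true undamped equation with $F^{-1}b=F_*^{-1}b_*$ at $t_0$. Define
\[
y^+(t)=\int_0^t\exp\Bigl(-\int_{t_0}^{t'}d^+\Bigr)F(0,0,t')^{-1}b(t')\,dt' .
\]
All the requirements of (c) other than \eqref{eq:infl} follow from \eqref{eq:Z} and \eqref{eq:U}, if $K_3$ is large.

To check \eqref{eq:infl}, consider any sequence of stages with $M\to\infty$. The difference $F^{-1}b-F_*^{-1}b_*$ is $O(M^C\lambda^{-1/10})$ in $C^2$, and is negligible below. Since $\tau d^+\le\tau M$, the damping factor tends to $1$ uniformly for $|\sigma|\le1$, and in $C^2$ on compact subsets of $\sigma>0$.

Any limit of $h$ solves \eqref{eq:lim}, lies in $[0,1]$ on $(0,\eps/2]$, and equals $1$ at $\eps/2$. By Lemma~\ref{lem:lim}, $h\to h_*$ in $C^3_{\rm loc}((0,1])$, with $h_*$ normalized accordingly. By \eqref{eq:sys},
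\[
\tau F_*^{-1}b_*=\Bigl(\frac h{|P|^2}+\frac{\gamma h_\sigma}{\tau\varpi}\Bigr)\tau p_1-\frac{h_\sigma}{\varpi}\,q .
\]
We express $y^+$ in the basis $\tau p_1$, $-q/(H\kappa_1)$. Its coordinates tend to zero on $[0,t_0]$ by (a). For $\sigma_0\le\eps/2$ they vary by at most $Ch(\sigma_0)$ on $[-\eps/2,\sigma_0]$, since $h$ is increasing there. So by \eqref{eq:coef} they converge to
\[
\Gamma(\sigma)=(\sigma h_*(\sigma),h_*(\sigma))\quad(\sigma>0),\qquad \Gamma(\sigma)=0\quad(\sigma\le0),
\]
uniformly on the whole time interval and in $C^3_{\rm loc}((0,1])$.

With $f=1/h_*$ we have $\Gamma'\times\Gamma''=-h_*^3f''$, and for $\sigma>0$
\[
\Gamma'(\sigma_*)\times\bigl(\Gamma(\sigma)-\Gamma(\sigma_*)\bigr)=-h_*(\sigma_*)^2h_*(\sigma)\bigl(f(\sigma)-f(\sigma_*)-f'(\sigma_*)(\sigma-\sigma_*)\bigr).
\]
By Lemma~\ref{lem:lim}, the left side is negative for $0<\sigma<\sigma_*$ and vanishes to exactly third order at $\sigma_*$. It equals $-h_*(\sigma_*)^2$ for $\sigma\le0$. These properties are stable under the convergence just proved. Thus for large $M$ there is a time $T^+$, with $\sigma$ close to $\sigma_*$, at which the first two conditions of \eqref{eq:infl} hold with $M^C$ in place of $M$.

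For the third condition, let $n$ be a unit normal to $P$ and $E$ at $T^+$. Then $n=\pm F_0(t_1)p_3+o(1)$ and $|E'|\le M^C|N|/\tau$, with $C$ independent of $K$. Hence
\[
n\cdot A_*b_*=\frac{h}{|P|^2}\,n\cdot P'-\frac{h_\sigma}{\tau\varpi}\,n\cdot E'=\pm\kappa_3h+o(1),
\]
which is at least $M^{-C}$ in absolute value. Taking $K_3>C$ completes the proof of Proposition~\ref{prop:A}.

\section{Long waves on a thin layer}\label{sec:long}

We next estimate the linearization of \eqref{eq:pert} about the solution of a stage. The goal is a growth rate which does not involve $H$. Let $\varphi\in\TT$ be a second angle, which will stand for $\mu\eta\cdot a$, and set
\[
\DD=D+\mu\eta\partial_\varphi,\qquad S_\ell f=f(a+\ell,\theta+\lambda\xi\cdot\ell,\varphi+\mu\eta\cdot\ell).
\]
We extend \eqref{eq:L} to these variables by using $f-S_\ell f$ and $S_\ell X-X$. At real points $M^{-C}|\ell|\le|S_\ell X-X|\le M^C|\ell|$, by (iii). On a strip of width $r\le M^{-C}$ the kernel is holomorphic, and differs from its real values by a factor $1+O(rM^C)$. Since $|1-e^{ix}|\le2|x|^{3\alpha}$ and $\mu^{3\alpha}\le M$,
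\begin{equation}\label{eq:Lb}
\|\LL f\|_{r,\gamma}\le M^C\|f\|_{r,\gamma+3\alpha},\qquad 0\le\gamma\le4 .
\end{equation}

Let $\Pi$ be the orthogonal projection onto $\DD$-gradients. It is a Fourier multiplier of norm one. We call $z$ {\em admissible} if $\Pi(F^{-1}z)=0$. In the equation $z_t+Az+F^{-T}G=f$ with $G=\Pi G$, admissibility is preserved exactly when
\[
\Pi(F^{-1}F^{-T}G)=\Pi F^{-1}(f-2Az).
\]
On each slice this problem is coercive, with constant $M^{-C}$. The Lax--Milgram theorem, differentiation, and interpolation give
\begin{equation}\label{eq:G}
\|G\|_{r,\gamma}\le M^C(\|f\|_{r,\gamma}+\|z\|_{r,\gamma}),\qquad 0\le\gamma\le4 .
\end{equation}

\begin{lemma}\label{lem:long}
Let $\rho=M^{-K'}$, where $K'$ is a large constant. Let $K_2$ be large and $\alpha_0$ small in terms of $K'$. Put $r(t)=r_0-\rho|t-t_0|/8$, with $r_0\in[\rho/2,\rho]$. If $f$ is independent of $\varphi$, the admissible solution of
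\begin{equation}\label{eq:mean}
z_t+Az+\LL z+F^{-T}G=f,\qquad z(t_0)=0,
\end{equation}
satisfies
\[
\|z(t)\|_{r(t)}\le M^C\sup_{t'}e^{M^4|t-t'|}\|f(t')\|_{r(t')},
\]
where $t'$ runs between $t_0$ and $t$.
\end{lemma}

\begin{proof}
After eliminating $G$, the equation is linear and has order $3\alpha<1$. It can therefore be solved in both time directions with an arbitrarily small loss of radius, and it suffices to prove the estimate a priori. In this proof $C$ does not depend on $K'$. We drop the subscript $r(t)$, put
\[
R=\rho\|z\|_{r,1/2}+\|f\|,
\]
and write $O(R)$ for terms of norm at most $M^CR$. We may assume that $\lambda^{-1/10}\le\rho$, and that $x^{3\alpha}\le M+\rho x^{1/2}$ for $x\ge1$. Then
\begin{equation}\label{eq:aux}
\|z\|_{r,3\alpha}\le M\|z\|+R,\qquad \|G\|\le M^C(\|z\|+R).
\end{equation}

Let a bar denote the mean in $\theta$ and a tilde the remainder, and let $W=F^{-1}z$. At the frequency $(k,m)$ dual to $(a,\theta)$, the vector $\hat W$ is orthogonal and $\hat G$ is parallel to $k+\lambda m\xi$. For $m\ne0$ it follows that
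\[
|\xi\cdot\hat W|\le(|k|/\lambda)^{1/4}|\hat W|,\qquad |\xi\times\hat G|\le2(|k|/\lambda)^{1/4}|\hat G| .
\]
We apply the second bound to the part of $G$ produced by $z$, using \eqref{eq:Lb} and \eqref{eq:G}. The part produced by $f$ is $O(R)$ already. Thus
\begin{equation}\label{eq:gain}
\xi\cdot\widetilde W=O(R),\qquad Y\cdot\widetilde G=O(R).
\end{equation}
With $A^-=F^-_t(F^-)^{-1}=O(M^3)$, the expansion \eqref{eq:F} gives
\begin{align*}
Az&=A^-z+\cos\theta\,(\xi\cdot W)F^-Y_t+O(R),\\
(F^-)^{-1}z&=W+\cos\theta\,(\xi\cdot W)Y+O(R),\\
F^{-T}G&=(F^-)^{-T}\bigl(G-\cos\theta\,(Y\cdot G)\xi\bigr)+O(R).
\end{align*}
By \eqref{eq:gain}, each term containing $\cos\theta$ has mean $O(R)$. Hence
\begin{equation}\label{eq:bar}
(F^-)^{-1}\bar z=\overline W+O(R),\qquad \bar z_t+A^-\bar z+\overline{\LL z}+(F^-)^{-T}\overline G=O(R),
\end{equation}
and $\|Az-A^-z\|\le M^C(\|\bar z\|+R)$.

We now take $L^2$ products on each slice. Replacing the coefficients of the pressure terms, and the kernel of $\LL$, by their real values makes an error $O(R)$. Since $\langle G,W\rangle=\langle\overline G,\overline W\rangle=0$, the pressure contributes at most $M^CR(\|z\|+R)$ to the energy identities for $z$ and for $\bar z$.

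With real coefficients, $\LL=\nu(-D\cdot F^{-1}F^{-T}D)^\alpha$, as one sees by fixing $\theta-\lambda\xi\cdot a$. The function $x^\alpha$ is operator monotone, so
\[
0\le\LL\le(M^C\lambda^2)^\alpha\langle\partial\rangle^{2\alpha}\le M\langle\partial\rangle^{2\alpha}.
\]
As in \eqref{eq:aux}, this gives $\langle\LL z,z\rangle\le2M^3\|z\|^2+2MR^2$, and likewise for $\bar z$. The remaining term is
\[
\langle\LL\tilde z,\bar z\rangle=\frac{\nu c_\alpha}2\int\Bigl\langle\frac{\tilde z-S_\ell\tilde z}{|S_\ell X-X|^{3+2\alpha}},\ \bar z-S_\ell\bar z\Bigr\rangle\,d\ell .
\]
For $|\ell|\le\lambda^{-1/2}$ we use $\|\bar z-S_\ell\bar z\|\le C|\ell|^{1/2}\|z\|_{r,1/2}$. For larger $\ell$ we replace $X$ by $X^-$, with a relative error $M^C\lambda^{-1/2}$. The kernel is then independent of $\theta$, and the product vanishes. So this term is at most $M^C\lambda^{\alpha-1/4}\|z\|\|z\|_{r,1/2}\le M^CR\|z\|$.

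Altogether,
\begin{align*}
|\operatorname{Re}\langle z_t,z\rangle|&\le CM^3\|z\|^2+M^C\|z\|\|\bar z\|+M^CR(\|z\|+R),\\
|\operatorname{Re}\langle\bar z_t,\bar z\rangle|&\le CM^3\|\bar z\|^2+M^CR(\|z\|+R).
\end{align*}
With this $C$ let $\mathcal E=\|z\|^2+M^{2C}\|\bar z\|^2$. By \eqref{eq:norm}, the decrease of the radius contributes a negative term, and
\[
\frac{d\mathcal E}{d|t-t_0|}\le C'M^3\mathcal E+M^{C'}R^2-\frac{\rho}{C'}\|z\|_{r,1/2}^2 .
\]
For $K'>C'$ the right side is at most $M^4\mathcal E+2M^{C'}\|f\|^2$, and the lemma follows.
\end{proof}

\section{Construction of the exact solution}\label{sec:exact}

It remains to prove Proposition~\ref{prop:B}. We expand the new wave to a very high order, using the weight $w$ and Lemma~\ref{lem:long}. The residual is then so small that a crude estimate removes it.

We look for $b=z/\mu$ in \eqref{eq:pert}, where $z(a,\theta,\varphi,t)$ is admissible and
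\begin{equation}\label{eq:z}
z_t+Az+\LL z+\mu^{-1}(F^{-1}z\cdot\DD)z+F^{-T}G=0,\qquad G=\Pi G .
\end{equation}
Let $\zeta=F^{-T}\eta$ and $d=\nu(\mu^2\zeta\cdot\zeta)^\alpha$. These are now functions of $(a,\theta,t)$.

\subsection{Localization}
Let $\psi=(1+|\operatorname{Re}a|^2)^{1/2}-\cos\operatorname{Re}\theta$. On a thin strip of width $\rho$, the matrix $B[F,\eta]$ differs from its value at $(0,0)$ by at most $M^C(\psi^{1/2}+\rho)$. Also $|d||n|^{2\alpha}\le M$ for $|n|\le\mu$. By \eqref{eq:U} and Gr\"onwall's inequality, we may fix $L=M^C$ and then $\rho\le1/L$ as in Lemma~\ref{lem:long} with the following property. At each point of the strip, for $t'$ between $t_0$ and $t$, the propagator of $B[F,\eta]-d|n|^{2\alpha}$ is bounded by
\begin{equation}\label{eq:Xi}
M^C\,\frac{\Xi(t)}{\Xi(t')},\qquad\text{where}\quad \Xi=w(t)\exp\Bigl(-L\Bigl(1-\frac{|t-t_0|}2\Bigr)\psi\Bigr)\le1 .
\end{equation}

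Let $H^+$ be the amplitude attached to the data in (c), and put $\MM=M^+|H^+|\le(M^+)^{1+9K}$. Choose $K_3$ so that $\lambda$, $L$, $1/\rho$, and the finitely many powers $M^C$ in this paper are all at most $M^+$. In the rest of the proof, $c$ denotes exponents which are {\em independent of $K,K_1,K_2,K_3$}. The order of the expansion is $J=\lceil\MM^{c_0}\rceil$, where $c_0$ is such an exponent, fixed below. We take $K_2$ so large that all the quantities $(\MM J)^c$ that occur are less than $\mu^{1/100}$.

For $0\le k\le J+1$ let
\[
r_k(t)=\rho\Bigl(1-\frac k{4J}-\frac{|t-t_0|}8\Bigr).
\]
For a trigonometric polynomial $v=\sum_{0<|n|\le 2J+2}v^{(n)}e^{in\varphi}$ we set $[v]_k=\sum_n\sup|v^{(n)}|/\Xi$. The supremum is over $t$ and over the strip of width $r_k(t)$. By the Cauchy estimates, applying $D$ or $\partial_\varphi$, or passing from $L^2$ to $L^\infty$, costs at most $(\MM J)^c$ when $k$ is increased by one.

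Given such polynomials $f$ and $g$, the problem
\begin{equation}\label{eq:loc}
v_t+Av+d|\partial_\varphi|^{2\alpha}v+\zeta\pi=f,\qquad \zeta\cdot v=g,
\end{equation}
has a solution with
\begin{equation}\label{eq:locest}
[v]_k+[v_t]_k+[\pi]_k\le\MM^c\bigl([f]_k+[g]_k+[g_t]_k\bigr).
\end{equation}
Indeed, set $(\zeta\cdot\zeta)\pi=\zeta\cdot(f-2Av)-g_t-d|\partial_\varphi|^{2\alpha}g$, start from $v=g\zeta/(\zeta\cdot\zeta)$ at $t_0$, and use \eqref{eq:Xi}.

The next lemma shows that the dissipation is almost local on these functions.

\begin{lemma}\label{lem:diss}
We have $\LL v=d|\partial_\varphi|^{2\alpha}v+R_1v+R_2v$, where $R_1$ and $R_2$ preserve each harmonic in $\varphi$, and
\[
[R_1v]_{k+1}\le(\MM J)^c\mu^{-1/3}[v]_k,\qquad \|R_2v\|_{\rho/3}\le e^{-\sqrt\mu/2}[v]_k .
\]
\end{lemma}

\begin{proof}
Consider one harmonic $v=v^{(n)}e^{in\varphi}$. By subordination to the heat semigroup,
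\[
\LL v-d|n|^{2\alpha}v=\frac{\nu\alpha}{\Gamma(1-\alpha)}\int_0^\infty\bigl(e^{-\sigma n^2\mu^2\zeta\cdot\zeta}v-\mathcal H_\sigma v\bigr)\frac{d\sigma}{\sigma^{1+\alpha}},
\]
where
\[
\mathcal H_\sigma v=(4\pi\sigma)^{-3/2}\int e^{-(S_\ell X-X)\cdot(S_\ell X-X)/4\sigma}\,S_\ell v\,d\ell .
\]
Let $R_1$ and $R_2$ correspond to $\sigma<1/\mu$ and $\sigma>1/\mu$.

If we replace $S_\ell X-X$ by $F\ell$ and $S_\ell v$ by $e^{in\mu\eta\cdot\ell}v$, then $\mathcal H_\sigma v$ becomes exactly $e^{-\sigma n^2\mu^2\zeta\cdot\zeta}v$, since $\det F=1$. The errors in these two replacements are bounded by $\MM^c|\ell|^2$ and $(\MM J)^c|\ell|e^{2L\lambda|\ell|}\,\Xi\,[v]_k$. Both Gaussians are bounded by $e^{-|\ell|^2/(\MM\sigma)}$. For $\sigma<1/\mu$ the integrand in parentheses is therefore at most $(\MM J)^c\sigma^{1/2}\,\Xi\,[v]_k$. This proves the first bound.

For $\sigma>1/\mu$ we move the contour to $\ell+i\mu^{-1/2}(\operatorname{sgn}n)\eta$. This stays in the strip, because $\lambda\mu^{-1/2}\ll\rho/J$. The oscillating factor gains $e^{-|n|\sqrt\mu}$, and the Gaussian loses at most $e^{\MM}$. The term $e^{-\sigma n^2\mu^2\zeta\cdot\zeta}$ is at most $e^{-\mu/\MM}$. Minkowski's inequality gives the second bound.
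\end{proof}

\subsection{The expansion}
Write $z^0$ for the mean in $\varphi$, and $z^{\ne}=z-z^0$. With $W=F^{-1}z$ define
\[
\NN(z,z')=\mu^{-1}\bigl(W\cdot D-(\partial_\varphi^{-1}D\cdot W^{\ne})\partial_\varphi\bigr)z'+(\eta\cdot W^0)\partial_\varphi z' .
\]
If $z$ is admissible, then $\mu\eta\cdot W^{\ne}=-\partial_\varphi^{-1}D\cdot W^{\ne}$, so $\NN(z,z)$ is the nonlinear term in \eqref{eq:z}. The last term of $\NN$ has zero mean in $\varphi$.

Let $(v_0,\pi_0)$ solve \eqref{eq:loc} with $f=g=0$ and
\[
v_0(t_0)=H^+e^{-L(\sqrt{1+a\cdot a}-\cos\theta)}\,F(a,\theta,t_0)\,(y^+)'(t_0)\sin\varphi .
\]
By (c) and \eqref{eq:Xi}, $[v_0]_0+[\partial_tv_0]_0+[\pi_0]_0\le\MM^c$. Put $z_0=v_0$. For $1\le k\le J$ let $\NN_k=\sum_{i+j=k-1}\NN(z_i,z_j)$, and define $z_k=v_k+z_k^0$ as follows. The mean $z_k^0$ solves \eqref{eq:mean} with $f=-\NN_k^0$ and a pressure $G_k$. The pair $(v_k,\pi_k)$ solves \eqref{eq:loc} with
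\[
f=-\NN_k^{\ne}-R_1v_{k-1}-\mu^{-1}F^{-T}D\partial_\varphi^{-1}\pi_{k-1},\qquad g=-\mu^{-1}\partial_\varphi^{-1}D\cdot(F^{-1}v_{k-1}).
\]
The degree of $v_k$ in $\varphi$ is at most $k+1$. Set
\[
\mathsf n_k=[v_k]_k+[\partial_tv_k]_k+[\pi_k]_k+\mu^{1/2}\sup_t\frac{\|z_k^0\|_{r_k(t)}}{w(t)} .
\]
We estimate $v_k$ by \eqref{eq:locest} and Lemma~\ref{lem:diss}, and $z_k^0$ by Lemma~\ref{lem:long} and \eqref{eq:U}. Each term of $\NN_k^{\ne}$ contains a factor $v_i$, and so carries the weight $\Xi$. Each term of $\NN_k^0$ contains the factor $\mu^{-1}$. Hence
\[
\mathsf n_k\le(\MM J)^c\mu^{-1/3}\Bigl(\mathsf n_{k-1}+\sum_{i+j=k-1}\mathsf n_i\mathsf n_j\Bigr).
\]
Comparison with the Catalan numbers gives $\mathsf n_k\le\mu^{-3k/10}$ for $1\le k\le J$.

Let $\hat z=\sum_{k\le J}z_k$, with pressure $\sum_k(G_k+\mu^{-1}\DD\partial_\varphi^{-1}\pi_k)$. If the nonlinear term is written as $\NN$, the residual of $\hat z$ in \eqref{eq:z} is
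\[
\sum_{i+j\ge J}\NN(z_i,z_j)+R_1v_J+\mu^{-1}F^{-T}D\partial_\varphi^{-1}\pi_J+\sum_kR_2v_k .
\]
Also $\DD\cdot(F^{-1}\hat z)=D\cdot(F^{-1}v_J)$. Both are at most $e^{-3J}$ in $\|\cdot\|_{\rho/4,4}$.

The field $\Pi F^{-1}\hat z$ and its time derivative are at most $e^{-2J}$ in the same norm. To see this, note that only frequencies $(k,m,n)$ with $n\neq0$ occur. Where $|k+\lambda m\xi+\mu n\eta|\ge1$ we use the bound for the divergence. Elsewhere $|k|+|m|\ge\mu/(2\lambda)$, and analyticity gains a factor $e^{-\sqrt\mu}$.

Thus $z^{\rm app}=\hat z-F\Pi F^{-1}\hat z$ is admissible, and solves \eqref{eq:z} up to a residual $\mathcal R$, with
\begin{equation}\label{eq:app}
\|\mathcal R\|_{\rho/4,3}\le e^{-J},\qquad \|z^{\rm app}-v_0\|_{\rho/4,4}\le\mu^{-1/4}w+e^{-J}.
\end{equation}

\subsection{Removing the residual}
We solve for $e=z-z^{\rm app}$ with $e(0)=0$, eliminating the pressure by \eqref{eq:G}. We use the radius $r=\rho/4-\rho t/8$. Since $\eta\cdot F^{-1}v_0=0$, the vector field $\mu^{-1}F^{-1}z^{\rm app}\cdot\DD$ has coefficients of size $\MM^c\mu^{-1/4}$. In five variables, multiplication maps $H^3\times H^{5/2}$ to $H^{5/2}$. So \eqref{eq:Lb} and \eqref{eq:G} give
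\[
\|e_t\|_{r,5/2}\le\MM^c\bigl(\|e\|_{r,3}+e^{-J}\bigr)+\MM^c\bigl(\mu^{-1/4}+\|e\|_{r,3}\bigr)\|e\|_{r,7/2}.
\]
Pair this with $\|e\|_{r,7/2}$. While $\|e\|_{r,3}\le\mu^{-1/4}$, the decrease of the radius absorbs the terms containing $\|e\|_{r,7/2}^2$, and
\[
\frac d{dt}\|e\|_{r,3}^2\le\MM^c\bigl(\|e\|_{r,3}^2+e^{-2J}\bigr).
\]
By \eqref{eq:app}, this $c$ does not depend on $c_0$. We fix $c_0=c+2$, and obtain $\|e\|_{r,3}\le e^{-J/2}$ on $[0,T^+]$, which closes the bootstrap. The estimate uses no cancellation, so it holds for Fourier truncations of the equation. Passing to the limit gives a real admissible solution $z$ of \eqref{eq:z}, with
\begin{equation}\label{eq:exact}
\|z\|_{\rho/8}\le\MM^cw+2e^{-J/2},\qquad \|z-v_0\|_{\rho/8}\le2\mu^{-1/4}.
\end{equation}
Differentiating \eqref{eq:z} and the pressure equation in time, we also get $|\partial_t^jz|_{\rho/16}\le\MM^c$ for $j\le4$.

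For each $\varphi_0$, the function $b=\mu^{-1}z(a,\lambda\xi\cdot a,\varphi_0+\mu\eta\cdot a,t)$ solves \eqref{eq:pert}. It therefore defines a smooth solution of \eqref{eq:NS}. Let $u^+$ be the one with $\varphi_0=0$. Expanding $z$ in a Fourier series in $(\theta,\varphi)$, we deduce \eqref{eq:incr} from \eqref{eq:exact}.

\subsection{The new flow map}
Finally we verify (iii) with size $M^+$. Substitute $\theta=\lambda\xi\cdot a$, and define $V(a,\varphi,t)$ and $Y^+(a,t)$ by
\[
V=F^{-1}z,\qquad Y^+\sin\varphi=\int_0^tF^{-1}v_0\,dt' .
\]
Then $Y^+\perp\eta$ and $Y^+(0,t)=H^+y^+(t)$. On the strip of width $\MM^{-3}$, both functions and their first four time derivatives are bounded by $\MM^c$, and
\[
V=Y_t^+\sin\varphi+O(\MM^c\mu^{-1/4}).
\]
The flow maps of the solutions above are $X^\sharp(a+\Psi/\mu,t)$, evaluated at $\varphi=\varphi_0+\mu\eta\cdot a$, where
\[
\Psi_t=V(a+\Psi/\mu,\ \varphi+\eta\cdot\Psi,\ t),\qquad \Psi(a,\varphi,0)=0 .
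\]
Both shifts $\Psi/\mu$ and $\eta\cdot\Psi$ remain $O(\MM^c\mu^{-1/4})$. So $\Psi$ exists on half of the strip, and equals $Y^+\sin\varphi+O(\MM^c\mu^{-1/4})$ there. Put
\[
Z^+=\mu\bigl(X^\sharp(a+\Psi/\mu,t)-X^\sharp(a,t)\bigr).
\]
The difference $Z^+-(\nabla X^\sharp)Y^+\sin\varphi$ is $O(\MM^c\mu^{-1/4})$, and both of its terms have four time derivatives bounded by $\MM^c$. By interpolation on $[0,T^+]$, the first two time derivatives of the difference are at most $\MM^c\mu^{-1/8}\le\mu^{-1/10}$.

This is \eqref{eq:Z} for the new stage, provided that $K_1\ge c(1+9K)$. Since $c$ is independent of $K_1,K_2,K_3$, the constants can indeed be chosen in the order stated in Section~\ref{sec:red}. Proposition~\ref{prop:B} is proved, and with it Theorems~\ref{thm:euler} and~\ref{thm:ns}.

\begin{thebibliography}{99}

\bibitem{AB} L.~Alp\"oge and T.~Buckmaster, Blowup for the Euler equations with smooth forcing, preprint, 2026.

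\bibitem{ABC} L.~Alp\"oge, T.~Buckmaster, and M.~P.~Coiculescu, Finite-time singularity formation for the three-dimensional Euler equations, arXiv:2611.26772.

\bibitem{BB} C.~Bardos and S.~Benachour, Domaine d'analycit\'e des solutions de l'\'equation d'Euler dans un ouvert de $\RR^n$, Ann. Scuola Norm. Sup. Pisa 4 (1977), 647--687.

\bibitem{CH} J.~Chen and T.~Y.~Hou, Singularity formation in 3D Euler equations with smooth initial data and boundary, Proc. Natl. Acad. Sci. USA 122 (2025), e2500940122.

\bibitem{CKV} P.~Constantin, I.~Kukavica, and V.~Vicol, Contrast between Lagrangian and Eulerian analytic regularity properties of Euler equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016), 1569--1588.

\bibitem{CMZ} D.~C\'ordoba and L.~Mart\'inez-Zoroa, Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force, arXiv:2309.08495.

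\bibitem{CMZZ} D.~C\'ordoba, L.~Mart\'inez-Zoroa, and F.~Zheng, Finite time blow-up for the hypodissipative Navier Stokes equations with a force in $L^1_tC^{1,\epsilon}_x\cap L^\infty_tL^2_x$, preprint, 2024.

\bibitem{CC} A.~D.~D.~Craik and W.~O.~Criminale, Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier--Stokes equations, Proc. Roy. Soc. London A 406 (1986), 13--26.

\bibitem{E} T.~M.~Elgindi, Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\RR^3$, Ann. of Math. 194 (2021), 647--727.

\bibitem{FV} S.~Friedlander and M.~M.~Vishik, Instability criteria for the flow of an inviscid incompressible fluid, Phys. Rev. Lett. 66 (1991), 2204--2206.

\bibitem{JMR} J.-L.~Joly, G.~M\'etivier, and J.~Rauch, Coherent and focusing multidimensional nonlinear geometric optics, Ann. Sci. \'Ecole Norm. Sup. 28 (1995), 51--113.

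\bibitem{KTVZ} I.~Kukavica, R.~Temam, V.~Vicol, and M.~Ziane, Local existence and uniqueness for the hydrostatic Euler equations on a bounded domain, J. Differential Equations 250 (2011), 1719--1746.

\bibitem{KV} I.~Kukavica and V.~Vicol, On the analyticity and Gevrey-class regularity up to the boundary for the Euler equations, Nonlinearity 24 (2011), 765--796.

\bibitem{LH} A.~Lifschitz and E.~Hameiri, Local stability conditions in fluid dynamics, Phys. Fluids A 3 (1991), 2644--2651.

\bibitem{O} OpenAI, Finite time blowup for the Euler equation, preprint, 2026.

\bibitem{Z} F.~Zheng, Finite-time blowup of the Euler equation without forcing, arXiv:2610.02509.

\end{thebibliography}

\end{document}
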